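# Two-type annihilating random walks with arbitrary jump rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Particles of types $A$ and $B$ perform random walks at rates $\alpha$ and $\beta$, and opposite types annihilate on contact. Bramson and Lebowitz found the order of the particle densities on $\mathbb Z^d$ when $\alpha=\beta$. We prove the conjecture that their asymptotics hold for all $\alpha,\beta>0$, for both equal and unequal initial densities. The proof works on every infinite transitive unimodular graph. For equal densities we also obtain exact asymptotics on $\mathbb Z^d$ for every $d\ne4$. For $d\ge5$ the constant is explicit. For $d\le3$ the rescaled system converges to the unique solution of a nonlinear heat equation started from white noise.

## 1. Introduction

Let $G$ be an infinite, connected, locally finite, vertex-transitive, unimodular graph with root $o$. Examples are $\mathbb Z^d$, regular trees, and all infinite Cayley graphs. Let $(\xi_0(x))_{x\in G}$ be i.i.d. integers with law $\nu$. Site $x$ starts with $\xi_0(x)^+$ particles of type $A$ and $\xi_0(x)^-$ of type $B$.

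The particles perform independent continuous-time simple random walks, at rate $\alpha$ for type $A$ and rate $\beta$ for type $B$. When a particle jumps onto a site holding the opposite type, it and one such particle die. Write $A_t(x)$ and $B_t(x)$ for the numbers of living particles at $x$, and set
$$\xi_t=A_t-B_t,\qquad \rho^A_t=\mathbb EA_t(o),\qquad \rho^B_t=\mathbb EB_t(o).$$
Both densities are nonincreasing, and $\rho_t^A-\rho_t^B=\mathbb E\xi_0(o)$. When they are equal we write $\rho_t$. The case $\beta=0$ is the continuous-time version of the parking model of Damron, Gravner, Junge, Lyu and Sivakoff [DGJLS].

Let $\Delta$ be the generator of the rate-one walk, and let $P_t=e^{t\Delta}$ have kernel $p_t(x,y)$. Put
$$p_t=p_t(o,o)=\max_{x,y}p_t(x,y),\qquad g_t=\int_0^tp_s\,ds .$$
By theorems of Gromov, Trofimov and Varopoulos (see [W, §§5, 14]), one of two cases occurs.

- Balls of radius $r$ have volume $\asymp r^d$ for an integer $d\ge1$, and $p_t\asymp t^{-d/2}$ for $t\ge1$.
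- The function $p_t$ decays faster than every power. We then set $d=\infty$.

Thus $g_t$ has order $\sqrt t$, $\log t$ and $1$ for $d=1$, $d=2$ and $d\ge3$ respectively.

### Previous results

**Equal rates.** For $\alpha=\beta$ and Poisson initial data on $\mathbb Z^d$, Bramson and Lebowitz [BL91] proved
$$\rho_t\asymp t^{-\min(d/4,1)}\quad\text{if }\mathbb E\xi_0(o)=0,\qquad\qquad -\log\rho^A_t\asymp t/g_t\quad\text{if }\mathbb E\xi_0(o)<0. \tag{1.1}$$
In [BL01] they found the constant and a Gaussian scaling limit for equal densities and $d\le3$. They deferred $d\ge4$ to a later paper, which to my knowledge has not appeared. Their proofs rely on the two types having the same motion.

**Unequal rates.** The asymptotics (1.1) were conjectured to persist for different rates; see [KR, LC] and the account in [JJLS, §1]. For equal densities two lower bounds were known. Cabezas, Rolla and Sidoravicius [CRS] proved $\rho_t\ge c/t$ on a large class of transitive graphs. Johnson, Junge, Lyu and Sivakoff [JJLS] proved $\rho_t\ge c(t\log t)^{-d/4}$ on $\mathbb Z^d$ for $d\le3$. For distinct positive rates I know of no upper bound of the conjectured order, in any dimension or in either regime.

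**One type frozen.** Bou-Rabee and Panagiotis [BP] recently treated discrete-time parking on $\mathbb Z^d$ by comparison with the divisible sandpile, a method that uses the immobility of the spots. At criticality they obtain the order $t^{-d/4}$ and a scaling limit for $d\le3$, and bounds $c/t$ and $C\log t/t$ for $d\ge4$. Below criticality they obtain decay $\exp(-\Theta(t^{d/(d+2)}))$. So the second half of (1.1) fails when the majority type is frozen.

### New results

In Theorems 1–3, the rates $\alpha,\beta>0$ are arbitrary. Constants may depend on $G,\alpha,\beta,\nu$.

**Theorem 1 (equal densities).** *Let $\nu$ have mean zero and variance $\sigma^2\in(0,\infty)$.*

*(a) For $t\ge1$, $\ \rho_t\asymp t^{-\min(d/4,1)}$.*

*(b) If $5\le d\le\infty$, then*
$$\lim_{t\to\infty}t\rho_t=\frac{g_\infty}{\alpha+\beta}.$$

Here $1/g_\infty$ is the probability that simple random walk never returns to its starting point.

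To state the scaling limit, let $L=\frac1{2d}\sum_k\partial_k^2$ and $\phi(u)=\alpha u^+-\beta u^-$. Given a distribution $W$ on $\mathbb R^d$, call a measurable function $u$ on $(0,\infty)\times\mathbb R^d$ a *solution* of
$$\partial_tu=L\phi(u),\qquad u(0)=W \tag{1.2}$$
if $t^{7/8}u(t,x)/(1+|x|)$ is essentially bounded on $(0,T]\times\mathbb R^d$ for each $T$, and
$$\langle W,f(0,\cdot)\rangle+\iint\big(u\,\partial_tf+\phi(u)Lf\big)=0\qquad\text{for all }f\in C_c^\infty([0,\infty)\times\mathbb R^d).$$
Define
$$a_t^N=N^{-d/2}\sum_xA_{N^2t}(x)\delta_{x/N},\qquad b_t^N=N^{-d/2}\sum_xB_{N^2t}(x)\delta_{x/N}.$$

**Theorem 2 (scaling limit).** *Let $G=\mathbb Z^d$ with $d\le3$. Let $\nu$ have mean zero, variance $\sigma^2>0$, and finite moments of all orders. Let $W$ be $\sigma$ times standard white noise on $\mathbb R^d$.*

*Almost surely, (1.2) has a unique solution $u$. As $N\to\infty$, the pair $(a^N_t\,dt,\ b^N_t\,dt)$ converges in law to $(u^+,u^-)$, in the vague topology of measures on $[0,\infty)\times\mathbb R^d$. Moreover,*
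$$\lim_{t\to\infty}t^{d/4}\rho_t=\Big(1-\frac d4\Big)\,\mathbb E\int_{[0,1]^{1+d}}u^+=\sigma\,c_d(\alpha,\beta),$$
*where $c_d(\alpha,\beta)\in(0,\infty)$ does not depend on $\nu$.*

For $\alpha=\beta$ the equation is linear, and $c_d=(2\pi)^{-1/2}(4\pi\alpha/d)^{-d/4}$, in agreement with [BL01].

**Theorem 3 (unequal densities).** *Suppose that $\mathbb E\xi_0(o)<0$, $\mathbb P(\xi_0(o)>0)>0$, and $\mathbb Ee^{\theta_0|\xi_0(o)|}<\infty$ for some $\theta_0>0$. Then, for all large $t$,*
$$e^{-Ct/g_t}\le\rho_t^A\le e^{-ct/g_t}.$$

A lemma from the proof of Theorem 3 also answers the first half of Open Question 2 of [DGJLS] in the generality in which it was asked. The case of $\mathbb Z^d$ is due to [BP].

**Corollary 4.** *Consider the discrete-time parking model on any transitive, unimodular, infinitely accessible triple $(G,K,\Gamma_K)$ in the sense of [DGJLS]. For every car density $p<1/2$, the expected total number of visits to the root is finite.*

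I do not prove that $t\rho_t$ converges when $d=4$, and I do not identify the exponential constant in Theorem 3.

### Method

The overall plan for the upper bound is that of [BL91]: show that the two types are locally balanced, and that local coexistence forces annihilation. We replace the equal-rate arguments by two inequalities that hold for all rates. Proposition 7 says that at every time the particle field fluctuates no more than an i.i.d. field of variance $\sigma^2$. Proposition 8 bounds the loss of density from below by the overlap of the smoothed $A$ and $B$ fields.

The labelled construction and its tracers come from [BL91, BL01, CRS]. Deriving a rate equation from a variance bound, as in Section 5, is the strategy used by van den Berg and Kesten [BK] for coalescing walks.

## 2. Construction and tracers

We use unimodularity through the mass transport principle [LP, Ch. 8]: if $m(x,y)\ge0$ is invariant under the diagonal action of $\mathrm{Aut}(G)$, then $\sum_ym(o,y)=\sum_ym(y,o)$. Throughout, $\kappa=\max(\alpha,\beta)$ and $\sigma^2=\mathbb E\xi_0(o)^2<\infty$.

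Two paths *meet* if they are at the same site at the same time. Let $\gamma$ be a deterministic path with $J$ jumps on a time interval of length $S$. Let $h_x(\gamma)$ be the probability that a walk of a given rate at most $\kappa$, started from $x$ at the beginning of the interval, meets $\gamma$. Then
$$\sum_xh_x(\gamma)\le1+J+\kappa S. \tag{2.1}$$
Indeed, counting measure is invariant for the walk. A first meeting occurs at the initial time, at a jump of $\gamma$, or at a jump of the walk onto $\gamma$, and these give the three terms.

**Labels.** To each $i=(x,j)$ with $j\in\mathbb Z\setminus\{0\}$, attach an independent uniform priority and an independent walk $X^i$ started at $x$. The label has type $A$ and rate $\alpha$ if $j>0$, and type $B$ and rate $\beta$ if $j<0$. It is initially alive if $0<j\le\xi_0(x)$ or $\xi_0(x)\le j<0$.

A living particle that jumps onto living particles of the opposite type dies together with the one of highest priority. *The path $X^i$ continues after $i$ dies.*

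Let $\omega_x$ denote all the data at $x$, including $\xi_0(x)$. The $\omega_x$ are independent. Let $\mathcal F_t$ be generated by the initial data, the priorities, and the paths up to time $t$.

Call an adapted process a *walker* if it jumps to a uniformly chosen neighbor at a predictable rate in $[0,\kappa]$. Define the symmetric probability kernel
$$r_T(x,y)=\frac1T\int_0^\infty e^{-s/T}p_s(x,y)\,ds.$$
It satisfies
$$\Delta r_T(\cdot,y)=\frac{r_T(\cdot,y)-\mathbf 1_y}{T}. \tag{2.2}$$

**Lemma 5.** *Let $X,Y$ be walkers started at $x,y$ that never jump simultaneously. Then*
$$\mathbb P(X\text{ and }Y\text{ meet by time }T\mid\mathcal F_0)\le C\,\frac T{g_T}\,r_T(x,y).$$

*Proof.* By (2.2), $e^{-2\kappa s/T}r_T(X_s,Y_s)$ is a bounded supermartingale. Stop it when the walkers meet, and use $r_T(z,z)\ge g_T/(eT)$. ∎

Now consider two systems with the same paths and priorities, started from $\xi_0$ and $\xi_0'$. For the moment suppose both have finitely many particles. A *discrepancy* is a label alive in exactly one system. Its sign is $+$ if it is an $A$ alive only in the first system or a $B$ alive only in the second. Otherwise its sign is $-$. The signs at $y$ sum to $\xi_t(y)-\xi'_t(y)$.

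**Lemma 6.** *The discrepancies are carried by walkers, called tracers, that never jump simultaneously. Exactly $|\xi_0(x)-\xi_0'(x)|$ tracers start at $x$, all of the same sign, and none is created later. A tracer keeps its sign. It can be cancelled only together with a tracer of opposite sign at the same site.*

*Proof.* Suppose that $i$ jumps to $y$. The set of discrepancies changes only in the following cases.

- The label $i$ is a discrepancy and kills $j$. Then $i$ ceases to be a discrepancy, and the discrepancy status of $j$ is reversed.
- The label $i$ is alive in both systems, and kills $j$ in one and nothing in the other. Then $j$ was a discrepancy, and $i$ replaces it.
- The label $i$ is alive in both systems, and kills $j$ in one and $j'\neq j$ in the other, where $j$ has the higher priority. Then $j$ was a discrepancy and ceases to be one, and the status of $j'$ is reversed.

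In each case either one discrepancy at $y$ is replaced by another at $y$, or two discrepancies at $y$ disappear. Annihilations preserve the sum of the signs at $y$. So a replacement preserves the sign, and a disappearing pair has opposite signs.

Let each tracer follow its current label, pass to the new label at a replacement, and freeze when cancelled. It moves only when its current label jumps, so it is a walker. Distinct tracers follow distinct labels. ∎

**Infinite systems.** For finite $\Lambda\subset G$, keep only the particles born in $\Lambda$. By Lemmas 5 and 6, adding a site $x$ to $\Lambda$ changes the history at $y$ up to time $T$ with probability at most $C_Tr_T(x,y)$. This is summable in $x$.

Hence the history at each site almost surely stabilizes as $\Lambda\uparrow G$, and the limit does not depend on the exhaustion. This limit is the infinite system. It is adapted and equivariant, and it obeys the same local rule.

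Lemma 6 passes to the limit for the pairs of systems used below. Each tracer makes at most a Poisson number of jumps by time $T$, so its path stabilizes. By Lemma 5, uniformly in $\Lambda$, the tracers reaching $y$ by time $T$ are with high probability born in a fixed finite set. So no discrepancy comes in from infinity.

## 3. Two inequalities

For a function $F$ of the system, let $F^x$ be its value when site $x$ is initially emptied. It does not depend on $\omega_x$. We use the Efron–Stein inequality and its $L^q$ version:
$$\operatorname{Var}F\le\sum_x\|F-F^x\|_2^2,\qquad \|F-\mathbb EF\|_q^2\le C_q\sum_x\|F-F^x\|_q^2\quad(q\ge2). \tag{3.1}$$
To see these, reveal the $\omega_x$ one at a time. The martingale increment of $F$ at $x$ equals that of $F-F^x$. Orthogonality gives the first inequality, and the Burkholder and Minkowski inequalities give the second.

**Proposition 7 (variance).** *For all $t\ge0$ and $f\in\ell^1(G)$,*
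$$\operatorname{Var}\sum_yf(y)A_t(y)\le\sigma^2\sum_yf(y)^2,$$
*and likewise for $B_t$. In particular,*
$$\operatorname{Var}P_sA_t(x)\le\sigma^2p_{2s},\qquad \operatorname{Var}P_sB_t(x)\le\sigma^2p_{2s}. \tag{3.2}$$

*Proof.* Let $F=\sum_yf(y)A_t(y)$. By Lemma 6, $\sum_y|A_t(y)-A_t^x(y)|\le|\xi_0(x)|$. Cauchy–Schwarz therefore gives
$$\mathbb E(F-F^x)^2\le\sum_yf(y)^2m(x,y),\qquad m(x,y)=\mathbb E\big[|\xi_0(x)|\,|A_t(y)-A^x_t(y)|\big].$$
The function $m$ is diagonally invariant and $\sum_ym(x,y)\le\sigma^2$. By mass transport, $\sum_xm(x,y)\le\sigma^2$. Now sum over $x$ and apply (3.1). ∎

For $a,b,\lambda\ge0$ put
$$\Psi_\lambda(a,b)=\frac{ab}{a+b+\lambda},\qquad\Psi_0(0,0)=0.$$
This function is continuous, nondecreasing in $a$ and $b$, and homogeneous of degree one in $(a,b,\lambda)$.

**Proposition 8 (annihilation).** *Let $t\ge0$, $S>0$, and $\lambda=\lambda(S)=\frac1S\int_0^Sp_{(\alpha+\beta)s}\,ds$. Then*
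$$\rho^A_t-\rho^A_{t+S}\ \ge\ \frac1{12S}\int_0^S\mathbb E\,\Psi_\lambda\big(P_{\alpha s}A_t(o),\,P_{\beta s}B_t(o)\big)\,ds .$$

*Proof.* Write $a_s=P_{\alpha s}A_t$, $b_s=P_{\beta s}B_t$, and $w_s=1/(a_s+b_s+\lambda)$. These fields are $\mathcal F_t$-measurable. Set
$$\mu=\frac1S\int_0^S\mathbb E[w_s(o)a_s(o)b_s(o)]\,ds\le\rho^A_t,\qquad\delta=\rho_t^A-\rho_{t+S}^A.$$
For particles $i,j$ of opposite types that are alive at time $t$, define
$$M_{ij}=\frac1S\int_0^Sw_s(X^i_{t+s})\,\mathbf 1\{X^i_{t+s}=X^j_{t+s}\}\,ds,\qquad M_i=\sum_jM_{ij}.$$
Let $D_i$ be the indicator that $i$ dies during $(t,t+S]$. For a quantity $Z_i$ attached to particles, let $[Z]$ be the expected sum of $Z_i$ over the particles, of both types, that are alive and at $o$ at time $t$.

Mass transport gives $[D]=2\delta$. Transporting each contribution to $M_i$ to the site of the meeting shows that each type contributes $\mu$ to $[M]$. So $[M]=2\mu$.

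If the paths of $i$ and $j$ meet, at least one of the two is dead by then. Thus $M_{ij}\le M_{ij}(D_i+D_j)$. Another mass transport gives
$$\mu\le[MD]. \tag{3.3}$$

We now bound $[M^2]$. Suppose $i$ has type $A$; the other case is symmetric. Given $\mathcal F_t$ and $X^i$, the variables $M_{ij}$ are independent, and their means sum to
$$\frac1S\int_0^S(w_sb_s)(X^i_{t+s})\,ds\le1.$$
So the off-diagonal terms of $M_i^2$ contribute at most $\mathbb E[M_i\mid\mathcal F_t]$ to $\mathbb E[M_i^2\mid\mathcal F_t]$.

For the diagonal terms, write $M_{ij}^2$ as twice an integral over $s<s'$. Given that the two paths are together at time $t+s$, they are together at time $t+s'$ with probability $p_{(\alpha+\beta)(s'-s)}$. Since $w_{s'}\le1/\lambda$, the choice of $\lambda$ gives
$$\mathbb E[M_{ij}^2\mid\mathcal F_t]\le2\,\mathbb E[M_{ij}\mid\mathcal F_t].$$
Hence $[M^2]\le3[M]=6\mu$. By (3.3) and Cauchy–Schwarz, $\mu^2\le[M^2][D]\le12\mu\delta$. ∎

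## 4. Proof of Theorem 1(a)

Let $\eta=\min(d/4,1)$.

### Upper bound

We prove, assuming only $\mathbb E\xi_0(o)\le0$ and $\sigma^2<\infty$, that
$$\rho^A_t\le Ct^{-\eta}\qquad(t>0). \tag{4.1}$$

Let $S\ge1$. Then $\lambda(S)\le Cg_S/S\le CS^{-\eta}$. For $s\in[S/2,S]$, (3.2) bounds the standard deviations of $P_{\alpha s}A_t(o)$ and $P_{\beta s}B_t(o)$ by $CS^{-\eta}$. Both variables have mean at least $\rho_t^A$.

So there is a constant $K$ with the following property. If $\rho^A_t\ge KS^{-\eta}$, then $\lambda(S)\le\rho^A_t$, and by Chebyshev's inequality both variables are at least $\rho_t^A/2$ with probability at least $1/2$. On that event $\Psi_\lambda\ge\rho_t^A/8$. Proposition 8 now gives
$$\rho_t^A\ge KS^{-\eta}\quad\Longrightarrow\quad\rho^A_{t+S}\le q\rho^A_t,\qquad q=\tfrac{383}{384}.$$

We may assume $\rho_0^A>0$. Put $t_0=0$ and
$$t_{n+1}=t_n+\max\Big\{1,\ \big(K/(q^{n+1}\rho^A_0)\big)^{1/\eta}\Big\}.$$
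Then $\rho^A_{t_n}\le q^n\rho^A_0$ by induction: either $\rho^A_{t_n}\le q^{n+1}\rho^A_0$ already, or the implication above applies. Since $t_n\le Cq^{-n/\eta}$, monotonicity gives (4.1).

### Lower bound for $d\le3$

Annihilations do not change $\xi$. Therefore
$$\mathbb E[\xi_t\mid\xi_0]=\xi_0+\int_0^t\Delta\,\mathbb E[\alpha A_s-\beta B_s\mid\xi_0]\,ds .$$
Pair this identity with $f=r_T(o,\cdot)$, where $T\ge1$. We have $\|f\|_1=1$, and $\|\Delta f\|_1\le2/T$ by (2.2). With (4.1), this gives
$$\mathbb E|\langle f,\xi_0\rangle|\le2\rho_t+Ct^{1-d/4}/T.$$
On the other hand, the Marcinkiewicz–Zygmund and Jensen inequalities give
$$\mathbb E|\langle f,\xi_0\rangle|\ge c\,\mathbb E\Big(\sum_xf(x)^2\xi_0(x)^2\Big)^{1/2}\ge c\,\|f\|_2\,\mathbb E|\xi_0(o)|.$$
Also $\|f\|_2^2=T^{-2}\int_0^\infty se^{-s/T}p_s\,ds\ge cT^{-d/2}$. Taking $T=Kt$, we obtain
$$2\rho_t\ge\big(cK^{-d/4}-C/K\big)\,t^{-d/4}.$$
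The bracket is positive for a large constant $K$, because $d<4$.

### Lower bound for $d\ge4$

This is the resampling argument of [CRS]. Lemma 5 makes it work on all our graphs.

Obtain $\xi'_0$ from $\xi_0$ by resampling each site independently with probability $\varepsilon$. The variables $n_x=|\xi_0(x)-\xi_0'(x)|$ are i.i.d., with $\mathbb P(n_x>0)\ge c\varepsilon$ and $\mathbb En_x\le C\varepsilon$.

On the event $\{n_o>0\}$, consider the tracer born at $o$ with the smallest label. It can be cancelled only by a tracer born elsewhere. By Lemma 5, the conditional probability that this happens by time $t\ge1$ is at most
$$C\varepsilon\,\frac t{g_t}\sum_yr_t(o,y)\le C\varepsilon t .$$
Take $\varepsilon=c'/t$, with $c'$ small enough that this is at most $1/2$. By mass transport, the expected number of discrepancies at $o$ at time $t$ is then at least $c\varepsilon/2$. Each discrepancy is a living particle in one of the two systems, so this expectation is at most $4\rho_t$. ∎

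## 5. Proof of Theorem 1(b)

Here $p_s\le Cs^{-5/2}$. By part (a) and (3.2), for all sites $x,y$ and all $s,v\ge1$,
$$\mathbb E\big|P_{\alpha s}A_v(x)\,P_{\beta s}B_v(y)-\rho_v^2\big|\le C\big(v^{-1}s^{-5/4}+s^{-5/2}\big). \tag{5.1}$$
Ignoring all deaths after time $v/2$ and applying (5.1) gives
$$\mathbb E[A_v(x)B_v(y)]\le Cv^{-2}\qquad(v\ge2). \tag{5.2}$$
The density is absolutely continuous. Its rate of decrease is the rate of annihilations at $o$:
$$-\rho_t'=\frac1{\deg o}\sum_{x\sim o}\mathbb E\big[\alpha A_t(x)\mathbf 1\{B_t(o)>0\}+\beta B_t(x)\mathbf 1\{A_t(o)>0\}\big]. \tag{5.3}$$
In particular $|\rho_t'|\le Ct^{-2}$ for $t\geq2$.

Put $S=t^{9/10}$, $t_0=t-2S$ and $t_1=t-S$. Then $\rho_{t_0}$ and $\rho_{t_1}$ both equal $\rho_t+o(1/t)$. The right side of (5.1) is $o(t^{-2})$ when $v\in\{t_0,t_1\}$ and $s\ge S/2$.

Fix neighbors $x,y$. Let $X,Y$ be independent walks from $x,y$ with rates $\alpha,\beta$, independent of the system. Let $\tau$ be their meeting time, and put $e(x,y)=\mathbb P(\tau=\infty)$. With $Z=A_t(x)B_t(y)$, we claim that
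$$e(x,y)\rho_t^2-o(t^{-2})\le\mathbb P(Z\ge1)\le\mathbb EZ\le e(x,y)\rho_t^2+o(t^{-2}). \tag{5.4}$$

Call $(i,j)$ a *candidate* if $i$ is an $A$ and $j$ is a $B$, both are alive at time $t_0$, and $X_t^i=x$, $X^j_t=y$.

**Upper bound in (5.4).** Let $Z_1$ count the candidates that are both alive at time $t_1$ and whose paths do not meet during $[t_1,t]$. Then $Z\le Z_1$. Reversing the two paths gives
$$\mathbb EZ_1=\mathbb E\big[A_{t_1}(X_S)B_{t_1}(Y_S);\ \tau>S\big].$$
By (5.2), replacing $\{\tau>S\}$ with $\{\tau>S/2\}$ changes this by at most $Ct^{-2}\,\mathbb P(S/2<\tau<\infty)=o(t^{-2})$. Apply the Markov property of $(X,Y)$ at time $S/2$, and then (5.1). The result is
$$\mathbb EZ_1=e(x,y)\rho_t^2+o(t^{-2}).$$

**Lower bound in (5.4).** Call a candidate *disturbed* if the path of a third particle alive at time $t_0$, of either type, meets $X^i$ or $X^j$ during $[t_1,t]$. Let $Z_2$ count the disturbed candidates.

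An undisturbed candidate is the only candidate. If it is counted by $Z_1$, then both its particles survive to time $t$. Hence $\mathbf 1\{Z\ge1\}\ge Z_1-Z_2$, and it suffices to show that $\mathbb EZ_2=o(t^{-2})$.

For a deterministic path $\gamma$ on $[t_1,t]$ with $J$ jumps, let $H(\gamma)$ be the $\mathcal F_{t_0}$-conditional expected number of particles alive at time $t_0$ whose paths meet $\gamma$. By (2.1),
$$\mathbb EH(\gamma)\le2\rho_{t_0}(1+J+\kappa S).$$
Write $\hat X_v=X_{t-v}$ and $\hat Y_v=Y_{t-v}$ for $v\in[t_1,t]$. Given $\mathcal F_{t_0}$, the future paths of different particles are independent. Reversing the candidate's paths therefore gives
$$\mathbb EZ_2\le\mathbb E\Big[P_{\alpha S}A_{t_0}(X_S)\,P_{\beta S}B_{t_0}(Y_S)\,\min\{1,H(\hat X)+H(\hat Y)\}\Big].$$
By (5.1), this is at most
$$\rho_{t_0}^2\,\mathbb E[H(\hat X)+H(\hat Y)]+o(t^{-2})\le CSt^{-3}+o(t^{-2})=o(t^{-2}).$$
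This proves (5.4).

**The rate equation.** Let $g(x,y)=\int_0^\infty p_s(x,y)\,ds$. The expected total time that $X$ and $Y$ spend together is $g(x,y)/(\alpha+\beta)$. The strong Markov property at $\tau$ gives $e(x,y)=1-g(x,y)/g_\infty$. Since $\Delta g(\cdot,o)=-\mathbf 1_o$, the average of $e(x,o)=e(o,x)$ over $x\sim o$ is $1/g_\infty$.

Both $A_t(x)\mathbf 1\{B_t(y)>0\}$ and $B_t(y)\mathbf 1\{A_t(x)>0\}$ lie between $\mathbf 1\{Z\ge1\}$ and $Z$. So (5.3) and (5.4) give
$$-\rho_t'=\frac{\alpha+\beta}{g_\infty}\,\rho_t^2+o(t^{-2}).$$
Since $\rho_t\ge c/t$, it follows that $(1/\rho_t)'\to(\alpha+\beta)/g_\infty$. Integrating proves the theorem. ∎

## 6. Proof of Theorem 2

Put $\varrho_N(t)=N^{d/2}\rho_{N^2t}$. By (4.1), $\varrho_N(t)\le Ct^{-d/4}$.

### Step 1. Subsequential limits

Since $t^{-d/4}$ is integrable at $0$, the measures $a^N_t\,dt$ and $b_t^N\,dt$ are tight, and their limits put no mass on $\{t=0\}$. By the central limit theorem, $a_0^N-b_0^N$ converges in law to $W$ in $H^{-2}_{\rm loc}$.

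Fix a subsequence along which these three objects converge jointly in law, say to $(a,b,W)$. By Helly's theorem we may also assume that $\varrho_N$ converges pointwise to a monotone function $\varrho$.

For a test function $f$, Dynkin's formula reads
$$\langle a_t^N,f_t\rangle=\langle a^N_0,f_0\rangle+\int_0^t\langle a^N_s,(\partial_s+\alpha L_N)f_s\rangle\,ds-K^N_t(f)+M_t^N(f). \tag{6.1}$$
Here $L_N$ is the rescaled lattice generator, so $L_Nf\to Lf$ uniformly. The term $K_t^N(f)$ is $N^{-d/2}$ times the sum of $f$ over the rescaled times and places of the annihilations up to time $t$. The martingale $M^N$ has jumps of size $O(N^{-d/2-1})$, coming from $O(N^d)$ sites. Hence
$$\mathbb EM^N_t(f)^2\le C_fN^{-2}\int_0^{N^2t}\rho_s\,ds\longrightarrow0.$$

The same formula holds for $b^N$, with $\beta$ in place of $\alpha$ and with the same $K^N$. Subtracting and passing to the limit gives, almost surely,
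$$\langle W,f_0\rangle+\langle a-b,\partial_tf\rangle+\langle\alpha a-\beta b,Lf\rangle=0\quad\text{for all test functions }f. \tag{6.2}$$
Also $K^N(f)\ge0$ when $f\ge0$. So, as distributions on $\{t>0\}$,
$$\partial_ta\le\alpha La,\qquad\partial_tb\le\beta Lb. \tag{6.3}$$

### Step 2. Pointwise bounds

We first show that, for $t\ge1$, $q\ge2$ and any cube $Q$ of side at most $6\sqrt t$,
$$\Big\|\sum_{y\in Q}A_t(y)\Big\|_q\le C_qt^{d/4}. \tag{6.4}$$
Call the sum $F$, and let $z$ be the center of $Q$. By (4.1), $\mathbb EF\le Ct^{d/4}$.

A walker $X$ started at $x$ satisfies, for each coordinate $k$,
$$\mathbb E\big[e^{\pm(X_t-x)_k/\sqrt t}\mid\mathcal F_0\big]\le\exp\big(\kappa t(\cosh(t^{-1/2})-1)\big)\le C.$$
So it is in $Q$ at time $t$ with conditional probability at most $Ce^{-|x-z|_\infty/\sqrt t}$. Now $|F-F^x|\le|\xi_0(x)|$, and $F=F^x$ unless one of the $|\xi_0(x)|$ tracers is in $Q$ at time $t$. Hence
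$$\mathbb E|F-F^x|^q\le C\,\mathbb E|\xi_0(o)|^{q+1}\,e^{-|x-z|_\infty/\sqrt t}.$$
By (3.1), $\|F-\mathbb EF\|_q^2\le C_qt^{d/2}$. This proves (6.4).

Apply the mean value inequality for nonnegative subsolutions of the heat equation to mollifications of $a$, using (6.3). It shows that $a$ has a locally bounded density on $\{t>0\}$, and that
$$U(\ell,z):=\operatorname*{ess\,sup}_{[\ell^2,4\ell^2]\times(z+[-\ell,\ell]^d)}a\ \le\ C\ell^{-d-2}\,a\Big((\ell^2/2,5\ell^2)\times\big(z+(-2\ell,2\ell)^d\big)\Big).$$
By (6.4), Minkowski's inequality and Fatou's lemma, $\|U(\ell,z)\|_{16}\le C\ell^{-d/2}$. Summing over dyadic $\ell\le\ell_0$, we get
$$\mathbb E\sum_\ell\sum_{z\in\ell\mathbb Z^d}\Big(\frac{\ell^{7/4}U(\ell,z)}{1+|z|}\Big)^{16}\le C\sum_\ell\ell^{28-8d}(1+\ell^{-d})<\infty,$$
because $d\le3$. Thus, almost surely, $t^{7/8}a(t,x)/(1+|x|)$ is essentially bounded on each strip $(0,T]\times\mathbb R^d$. The same holds for $b$.

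### Step 3. Segregation

We show that $ab=0$ almost everywhere. This requires convergence at fixed times, which we establish first.

For $f\in C_c^\infty(\mathbb R^d)$ and $t\le t'\le t+1$, (6.1) gives
$$\mathbb E|\langle a^N_{t'}-a^N_t,f\rangle|\le C_f\big[(t'-t)\varrho_N(t)+\varrho_N(t)-\varrho_N(t')\big]+o(1).$$
So at each continuity point $t>0$ of $\varrho$,
$$\lim_{h\downarrow0}\limsup_N\ \mathbb E\Big|\langle a_t^N,f\rangle-\frac1h\int_t^{t+h}\langle a_s^N,f\rangle\,ds\Big|=0.$$
The same holds for $b^N$. For fixed $h$, these time averages converge jointly in law to the corresponding averages of $a$ and $b$. Apply Lebesgue differentiation in time, for a countable dense family of $f$. It follows that for almost every $t$, the pair $(a_t^N,b_t^N)$ converges in law to $(a(t,\cdot),b(t,\cdot))$.

Now apply Proposition 8 at time $N^2t$ and site $\lfloor Nx\rfloor$, with $S=\varepsilon N^2$. Multiply by $N^{d/2}$ and integrate over $t\ge\delta$. The density side becomes
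$$\int_\delta^\infty\big(\varrho_N(t)-\varrho_N(t+\varepsilon)\big)\,dt\le C\varepsilon\delta^{-d/4}.$$
On the other side, the rescaled parameter is $N^{d/2}\lambda(\varepsilon N^2)\le C_\varepsilon N^{d/2-2}g_{N^2}$. This tends to zero because $d\le3$.

By the local central limit theorem, the rescaled walk kernels converge locally uniformly to Gaussian kernels. Since $\Psi$ is monotone, we may truncate the kernels to compact support, apply Fatou's lemma, and then remove the truncation. This gives, for each $x$,
$$\int_\delta^\infty\!\int_0^1\mathbb E\,\Psi_0\Big(\big(e^{\alpha v\varepsilon L}a(t)\big)(x),\ \big(e^{\beta v\varepsilon L}b(t)\big)(x)\Big)\,dv\,dt\le C\varepsilon\delta^{-d/4}.$$
Integrate over $x$ in a bounded set and let $\varepsilon\downarrow0$. By Step 2, the two arguments converge almost everywhere to $a(t,x)$ and $b(t,x)$. Fatou's lemma gives $\Psi_0(a,b)=0$ almost everywhere, almost surely.

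Therefore $u=a-b$ satisfies $a=u^+$ and $b=u^-$. By (6.2) and Step 2, $u$ is a solution of (1.2).

### Step 4. Uniqueness

Let $u$ and $\tilde u$ be solutions with the same $W$. Put
$$z(t,x)=\int_0^t\big(\phi(u)-\phi(\tilde u)\big)(s,x)\,ds .$$
Then $|z|\le C_Tt^{1/8}(1+|x|)$ for $t\le T$.

Test the difference of the two equations with $f(t,x)=\int_t^\infty\psi(s,x)\,ds$, where $\psi\in C_c^\infty$. This gives $Lz=u-\tilde u$. Hence
$$\partial_tz=k(t,x)\,Lz\quad\text{almost everywhere},$$
where $k$ is measurable and takes values between $\alpha$ and $\beta$.

Both $\partial_tz$ and $Lz$ are locally bounded on $\{t>0\}$. By the Calderón–Zygmund estimate, $z$ has one time derivative and two space derivatives in $L^q_{\rm loc}$ for every $q<\infty$. In particular it has a continuous version.

We use the Aleksandrov–Krylov maximum principle [Li, Theorem 7.1]. It says that a continuous function $v$ on a closed bounded cylinder, with these derivatives in $L^{d+1}$ and with $\partial_tv\le kLv$ almost everywhere, is bounded above by its maximum on the parabolic boundary. Apply it to
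$$v=z-\varepsilon(1+|x|^2+\kappa t).$$
Since $L|x|^2=1$, we have $\partial_tv\le kLv$. The growth bound on $z$ gives $v\le0$ at $t=\delta$ for all small $\delta$. It also gives $v\le0$ on $\{|x|=R,\ t\le T\}$ for all large $R$. So $v\le0$ on $(0,T]\times\mathbb R^d$.

Letting $\varepsilon\downarrow0$ gives $z\le0$. By symmetry $z=0$, and so $u=\tilde u$.

### Step 5. Conclusion

Steps 1–3 show that a solution exists for almost every $W$. By Step 4, in every subsequential limit the conditional law of $(a,b)$ given $W$ is the point mass at $(u^+,u^-)$, where $u$ is the unique solution. This proves convergence as $N\to\infty$ through the reals.

By (4.1) and Proposition 7, the variables $\int_0^1a^N_t([0,1)^d)\,dt$ are bounded in $L^2$. So their means converge. With $T=N^2$, this says
$$T^{d/4-1}\int_0^T\rho_s\,ds\longrightarrow I:=\mathbb E\int_{[0,1]^{1+d}}u^+ .$$
Since $\rho$ is monotone, the monotone density theorem gives $t^{d/4}\rho_t\to(1-d/4)I$. Theorem 1(a) shows that $0<I<\infty$. Finally, $\phi$ is positively homogeneous, so by uniqueness $I$ is proportional to $\sigma$. ∎

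## 7. Proof of Theorem 3

In this section $h_x(\gamma)$ refers to a walk of rate $\beta$. By mass transport, $\rho^A_t$ is the expected number of $A$-particles born at $o$ that are alive at time $t$.

### Lower bound

Condition on $\xi_0(o)>0$ and on the path $\gamma$ of particle $(o,1)$ during $[0,t]$. For $x\ne o$, the probability that no $B$-particle born at $x$ has a path meeting $\gamma$ is at least
$$\max\big\{\mathbb P(\xi_0(x)\ge0),\ 1-\rho_0^Bh_x(\gamma)\big\}\ge e^{-Ch_x(\gamma)}.$$
These events are independent, and the particle survives if they all occur. By Jensen's inequality and Lemma 5,
$$\rho_t^A\ge c\exp\Big(-C\sum_x\mathbb Eh_x(\gamma)\Big)\ge c\,e^{-Ct/g_t}.$$

### A tilting inequality

A tilt of the initial law is also used in [BP] for subcritical parking. We need an inequality that applies when both types move.

Choose $\theta\in(0,\theta_0)$ with $\mathbb Ee^{\theta\xi_0(o)}<1$. Define
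$$\nu'(k)=\nu(k)\,\frac{e^{\theta k}-1}{\theta k}\qquad(k\ne0).$$
These numbers sum to at most $\int_0^1\mathbb Ee^{s\theta\xi_0(o)}\,ds\le1$. Put the remaining mass at $0$. The law $\nu'$ has mean $-m'$, where
$$m'=\frac{1-\mathbb Ee^{\theta\xi_0(o)}}{\theta}>0.$$
It again satisfies the hypotheses of Theorem 3. Write $\mathbb E'$ and $\tilde\rho^A_t,\tilde\rho^B_t$ for the expectation and the densities under $\nu'$.

Call a function $F$ of finitely many $\omega_x$ *admissible* if, for every $x$, the difference $F-F^x$ lies between $0$ and $-\xi_0(x)$.

**Lemma 9.** *If $F$ is admissible, then $\mathbb Ee^{-\theta F}\le e^{-\theta\,\mathbb E'F}$.*

*Proof.* Fix all coordinates except $\omega_x$. Write $k=\xi_0(x)$ and $F-F^x=-vk$ with $v\in[0,1]$. By convexity,
$$e^{-\theta(F-F^x)}\le1+v(e^{\theta k}-1).$$
Integrate over $\omega_x$ and use the definition of $\nu'$:
$$\mathbb E_xe^{-\theta(F-F^x)}\le1-\theta\,\mathbb E'_x(F-F^x)\le e^{-\theta\,\mathbb E_x'(F-F^x)}.$$
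Thus $\mathbb E_xe^{-\theta F}\le e^{-\theta\,\mathbb E'_xF}$. The function $\mathbb E_x'F$ is admissible in the remaining coordinates, so we can iterate. ∎

### A moving sink

Fix $T\ge0$, $S\ge1$, and a path $\gamma$ on $[T,T+S]$ with at most $3\alpha S$ jumps. Consider the system of particles born in a finite set $\Lambda\ni o$, with one extra rule. At each time $s\in[T,T+S]$, after any annihilation at that time, every living $B$ at $\gamma_s$ is removed. Let $F$ be the number of particles removed in this way.

**The function $F$ is admissible.** Increase one $\xi_0(x)$ by one. This creates a single discrepancy: either an extra $A$ in the new system, or an extra $B$ in the old one. The case analysis of Lemma 6 shows that annihilations preserve this description.

The sink removes a common $B$ from both systems. If it removes the discrepancy, that particle is a $B$ of the old system, and the two systems agree from then on. So $F$ either is unchanged or decreases by one, which proves admissibility.

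**The mean of $F$.** We claim that
$$\liminf_{\Lambda\uparrow G}\mathbb E'F\ \ge\ cS/g_S-C\tilde\rho^A_TS^3. \tag{7.1}$$

The expected time that a rate-$\beta$ walk from $x$ spends together with $\gamma$, summed over $x$, equals $S$. By the strong Markov property, the term for $x$ is at most $h_x(\gamma)\int_0^Sp_{\beta s}\,ds$. Therefore $\sum_xh_x(\gamma)\ge cS/g_S$.

Since $\tilde\rho_T^B\ge m'$, the expected number of $B$-particles alive at time $T$ whose paths meet $\gamma$ is at least $cS/g_S$ in the limit $\Lambda\uparrow G$. Each such particle is removed by the sink, unless it is first killed by an $A$ that was alive at time $T$. It remains to bound the number of these exceptions.

Let $\bar h(z)$ be the probability that a rate-$\beta$ walk from $z$ visits the range of $\gamma$ within time $S$. By (2.1) for constant paths, $\sum_z\bar h(z)\le CS^2$. When an $A$ dies at $z$, the strong Markov property shows that its partner's path goes on to meet $\gamma$ with conditional probability at most $\bar h(z)$.

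The expected number of $A$-particles dying at $z$ during $(T,T+S]$ is at most the expected number alive at time $T$ whose paths visit $z$ in that interval. By (2.1) and dominated convergence, this is at most $\tilde\rho^A_T(1+\kappa S)$ in the limit. Summing over $z$ proves (7.1).

### Upper bound

Condition on $\omega_o$, with $\xi_0(o)=k>0$. Fix one of the $k$ particles born at $o$, and let $\gamma$ be its path on $[T,T+S]$. This path has more than $3\alpha S$ jumps with probability at most $e^{-\alpha S}$. Suppose it has at most that many.

If the particle survives to time $T+S$ in the system on $\Lambda$, then no living $B$ ever sits on $\gamma$. So $F=0$, and hence $F^o\le k$.

With $\gamma$ regarded as fixed, $F^o$ is an admissible function of the other coordinates, and $\mathbb E'F^o\ge\mathbb E'F-\mathbb E'|\xi_0(o)|$. By Lemma 9, the conditional survival probability is at most
$$e^{\theta k}\,\mathbb Ee^{-\theta F^o}\le Ce^{\theta k}e^{-\theta\,\mathbb E'F}.$$
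Let $\Lambda\uparrow G$, apply (7.1), sum over the $k$ particles, and average over $\omega_o$. This gives
$$\rho^A_{T+S}\le C\exp\big(-cS/g_S+C\tilde\rho_T^AS^3\big). \tag{7.2}$$

We use (7.2) twice. First, (4.1) gives $\tilde\rho_T^A\le CT^{-1/4}$. Taking $S=T^{1/12}$ and using $g_S\le C\sqrt S$, we get
$$\rho^A_{2T}\le C\exp(-cT^{1/24})\qquad(T\ge1).$$
This holds for every law satisfying the hypotheses of the theorem, so it holds for $\nu'$. In particular $\tilde\rho^A_TT^3$ is bounded.

Now take $T=S=t/2$ in (7.2). We obtain $\rho_t^A\le Ce^{-ct/g_t}$. ∎

## 8. Proof of Corollary 4

In the parking model, $\xi_0(x)=1$ (a car) with probability $p$, and $\xi_0(x)=-1$ (a spot) otherwise. Cars move in discrete time with kernel $K$. We use three facts from [DGJLS]: mass transport holds, $K$ is doubly stochastic, and infinitely many sites are accessible from each site. Let $K_{\min}>0$ be the smallest positive entry of $K$.

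Condition on there being a car at $o$, and on the range $R_t$ of the first $t$ steps of its path. As in [BP], let $F$ be the number of spots in $R_t$ that are vacant at time $t$. If the car is still unparked, then $F=0$.

Allow empty sites, and couple systems by using the same paths and tie-breaking variables. An extra car either remains extra, fills a spot that would have stayed vacant, or displaces one other car. An extra vacant spot either stays vacant or takes one car. So there is always exactly one discrepancy, and $F$ is admissible. It depends on finitely many sites, because cars move one step at a time.

Under $\nu'$, mass transport shows that each site is a vacant spot with probability at least $\nu'(-1)-\nu'(1)=m'$. Thus $\mathbb E'F\ge m'|R_t|$. Applying Lemma 9 to $F^o$ as above gives
$$\mathbb P(\text{the car from }o\text{ is unparked after }t\text{ steps})\le C\,\mathbb Ee^{-\theta m'|R_t|}. \tag{8.1}$$
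By mass transport, the expected number of visits to $o$ is at most the sum of (8.1) over $t\ge0$.

Let $U$ be a set of $n$ sites, and let $x\in U$. Let $f(y)$ be the expected number of visits to $x$ before leaving $U$, starting from $y$. There is a self-avoiding $K$-path of at most $n$ steps from $x$ to $U^c$. By double stochasticity and Cauchy–Schwarz along this path,
$$f(x)=\langle f,(I-K)f\rangle=\frac12\sum_{y,z}K(y,z)\big(f(y)-f(z)\big)^2\ge\frac{K_{\min}f(x)^2}{2n}.$$
So $f\le f(x)\le2n/K_{\min}$, and the expected exit time from $U$ is at most $2n^2/K_{\min}$ from any starting point.

The expected number of times $t$ with $|R_t|=n$ is therefore at most $2n^2/K_{\min}$. Hence the sum of (8.1) over $t$ is at most $C\sum_nn^2e^{-\theta m'n}<\infty$. ∎

## References

[BK] J. van den Berg and H. Kesten, Asymptotic density in a coalescing random walk model, *Ann. Probab.* 28 (2000).

[BL91] M. Bramson and J. L. Lebowitz, Asymptotic behavior of densities for two-particle annihilating random walks, *J. Stat. Phys.* 62 (1991).

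[BL01] M. Bramson and J. L. Lebowitz, Spatial structure in low dimensions for diffusion limited two-particle reactions, *Ann. Appl. Probab.* 11 (2001).

[BP] A. Bou-Rabee and C. Panagiotis, Sharpness and critical scaling of parking, arXiv:2609.02820 (2026).

[CRS] M. Cabezas, L. T. Rolla and V. Sidoravicius, Recurrence and density decay for diffusion-limited annihilating systems, *Probab. Theory Related Fields* 170 (2018).

[DGJLS] M. Damron, J. Gravner, M. Junge, H. Lyu and D. Sivakoff, Parking on transitive unimodular graphs, *Ann. Appl. Probab.* 29 (2019).

[JJLS] T. Johnson, M. Junge, H. Lyu and D. Sivakoff, Particle density in diffusion-limited annihilating systems, *Ann. Probab.* 51 (2023).

[KR] K. Kang and S. Redner, Scaling approach for the kinetics of recombination processes, *Phys. Rev. Lett.* 52 (1984).

[LC] B. P. Lee and J. Cardy, Renormalization group study of the $A+B\to\emptyset$ diffusion-limited reaction, *J. Stat. Phys.* 80 (1995).

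[Li] G. M. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

[LP] R. Lyons and Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.

[W] W. Woess, *Random Walks on Infinite Graphs and Groups*, Cambridge University Press, 2000.
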